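\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\round}[1]{\lfloor #1 \rfloor}
\newcommand{\roundup}[1]{\lceil #1 \rceil}

\begin{document}
\title{The optimal growth of the degree of log Iitaka fibrations.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the denominators in the canonical bundle formula one valuation at a time. As an application, if $(X,\Delta)$ is a log canonical pair of dimension $d$ and Kodaira codimension one with $r\Delta$ integral, then $m(K_X+\Delta)$ induces the Iitaka fibration for every multiple $m\ge C_d\,r^{2^{d+1}+1}$ of $r$. The exponent, which is $9$ for surfaces and $17$ for threefolds, is optimal. For every positive Kodaira dimension $\kappa$ we show that the optimal exponent is $2^{d+1}+2^{d-\kappa}-1$.
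\end{abstract}

\section{Introduction.}

Effective results on Iitaka fibrations are modelled on the case of a minimal elliptic surface $S\to C$. Kodaira's formula identifies the pluricanonical systems of $S$ with those of a $\Q$-divisor $K_C+B_C+M_C$. The discriminant $B_C$ has coefficients in a fixed DCC set and the moduli part $M_C$ has denominator $12$. Hence a fixed multiple of $K_S$ defines the fibration whenever $\kappa(S)=1$.

Fujino and Mori \cite{FM} extended this method to higher dimensions. Todorov \cite{To} bounded the denominators of the moduli part for klt pairs of relative dimension one. For klt pairs of Kodaira codimension one and dimension at most three, he deduced that $\round{N(K_X+\Delta)}$ induces the Iitaka fibration for an $N$ depending only on a rational DCC set containing the coefficients. Further cases were settled in \cite{TX,HMX2,HX2,BZ,CHL}. The existence of $N$ in all dimensions is proved in recent preprints of OpenAI \cite{OA1} and of Hu, Liu and Shen \cite[Corollary 1.2]{HLS}.

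It remains to find how the degree depends on the coefficients. Suppose that $r\Delta$ is integral. The method above makes $N$ a multiple of a common denominator of the moduli part, and Floris \cite{Fl} showed that this denominator has no polynomial bound in $r$, even for ruled surfaces. We avoid the common denominator and obtain the exact order of growth.

\begin{theo}\label{one}
For every $d\ge2$ there is a constant $C_d$ with the following property. Let $(X,\Delta)$ be a projective lc pair of dimension $d$ with $\kappa(K_X+\Delta)=d-1$ and $r\Delta$ integral. Then $|m(K_X+\Delta)|$ induces the Iitaka fibration for every multiple $m$ of $r$ with $m\ge C_d\,r^{2^{d+1}+1}$.
\end{theo}

For the general statement put
$$\Phi_r=\Big\{1-\frac{k}{rn}\ \Big|\ k,n\in\Z,\ 0\le k\le r,\ n\ge1\Big\},\qquad e(d,\kappa)=2^{d+1}+2^{d-\kappa}-1.$$
The DCC set $\Phi_r$ contains $\frac1r\Z\cap[0,1]$. We take the Iitaka fibration on a log resolution, giving the exceptional divisors coefficient one.

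\begin{theo}\label{all}
For every $d$ there is a constant $C_d$ with the following property. Let $(X,\Delta)$ be a projective lc pair of dimension $d$ with coefficients in $\Phi_r$ and $\kappa=\kappa(K_X+\Delta)\ge1$. Let $b$ be the least positive multiple of $r$ such that $\round{b(K_X+\Delta)}$ has a non-zero section on the generic fibre of the Iitaka fibration. Then $b\le C_d\,r^{2^{d-\kappa}}$, and $|\round{m(K_X+\Delta)}|$ induces the Iitaka fibration for every multiple $m$ of $b$ with $m\ge C_d\,r^{e(d,\kappa)}$.
\end{theo}

\begin{theo}\label{sharp}
Let $d\ge2$ and $1\le\kappa\le d$. There is $c_d>0$ such that for every $r\ge7$ there is a projective klt pair $(X,\Delta)$ of dimension $d$ and Kodaira dimension $\kappa$, with $r\Delta$ integral, for which no system $|\round{m(K_X+\Delta)}|$ with $m<c_d\,r^{e(d,\kappa)}$ induces the Iitaka fibration.
\end{theo}

Thus for coefficients in $\frac1r\Z$ the least $N$ in \cite[Theorem 1.2]{To} has order $r^9$ for surfaces and $r^{17}$ for threefolds. Theorems \ref{one} and \ref{sharp} use only published results. For $d-\kappa\ge2$, Theorem \ref{all} also uses three results from preprints, which are stated in Section 5. The constants $C_d$ come from the boundedness of Fano varieties and related theorems, and we do not compute them.

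The proof has two parts. In Section 3 we show that, for fibres of Fano type and dimension $f$, each single coefficient of the moduli part has denominator $O(r^{2^f})$. For $f=1$ this is the local bound of Floris. In Section 6 we show that such a local bound suffices for effective birationality on the base.

Several ideas are borrowed. Denominators of the moduli part are controlled through complements in \cite[Section 6]{Bi1} and \cite{CHL}, and the restriction to lc centres in Section 5 follows \cite{FG}. The use of pseudo-effective thresholds comes from \cite{HMX2,BZ}. Our induction squares the bound once for each dimension, as Hensley's estimate \cite{He} for lattice polytopes does. The examples in Section 7 are built from Sylvester sequences, as are Koll\'ar's examples \cite{Ko}. For sharp gaps of thresholds on surfaces see \cite{HS}.

\section{Preliminaries.}
\subsection{Notations and Conventions.}

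We work over $\C$ and follow \cite{KM}, and \cite{BZ} for generalised pairs. Results over $\C$ also apply to geometric generic fibres, whose ground fields are isomorphic to $\C$. All divisors have rational coefficients. We write $x\lesssim y$ if $x\le Cy$ with $C$ depending only on the dimension, and \emph{bounded} means $\lesssim1$. The letter $C$ denotes bounded positive integers, which may change from line to line.

A \emph{model} of a function field $\KK$ is a normal projective model, and its \emph{primes} are its prime divisors. A \emph{place} is the valuation of a prime of some model. A \emph{valuation} is a positive rational multiple of a place, and it is \emph{integral} if it is an integer multiple. The coefficient of a divisor or b-divisor $D$ at a place $P$ is $D_P$. Functions on places are extended homogeneously to valuations. The \emph{log order} of a top form at a place is its order plus one.

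We put $\KK_\Q=(\KK^*/\C^*)\otimes\Q$, written multiplicatively. If a subfield $\LL$ is algebraically closed in $\KK$, then $\KK^*\cap\LL_\Q=\LL^*$. A valuation is \emph{horizontal} over $\LL$ if it is trivial on $\LL$, and \emph{vertical} otherwise.

Let $r\le R$ be positive integers. A vector $c\in\Q^n$ is \emph{$(r,R)$-rational} if $mc\in\Z^n$ for some positive multiple $m\le R$ of $r$. We use two facts.
\begin{description}
\item[(D1)] Distinct $(r,R)$-rational numbers differ by at least $r/R^2$.
\item[(D2)] If $\langle c,\xi\rangle$ is $(r,R)$-rational for all $\xi\in\Z^n$ in a non-empty open cone, then $c$ is $(r,R)$-rational. Indeed, these $\xi$ represent all residue classes modulo any integer.
\end{description}

\subsection{Data and fibrations.}

A b-divisor has \emph{type $(r,R)$} if each of its coefficients is $(r,R)$-rational. Suppose that it descends to a smooth model and has snc support there. By (D2), applied to monomial valuations, at each point some multiple $m\le R$ of $r$ makes it Cartier.

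\begin{defin}
A \emph{datum of type $(r,R)$} on $\KK$ consists of the b-divisor $K$ of a rational top form, a nef $\Q$-Cartier b-divisor $M$ of type $(r,R)$, and an element $\psi\in\KK_\Q$. For each place put
$$a(P)=1+K_P+M_P-P(\psi),\qquad B_P=1-a(P).$$
Thus $K_X+B_X+M_X=\dv\psi$ on every model $X$, and $a$ is the generalised log discrepancy. The model $X$ is \emph{Calabi--Yau} if $a\ge0$ at all places and $a\le1$ at the primes of $X$. A place $P$ is \emph{tied}, with multiplicity $\mu\in\Z_{>0}$, if
$$\mu(1-B_P)\le1\quad\text{and}\quad r\mu(B_P+M_P)\in\Z.$$
\end{defin}

The last condition says that $r\mu P(\psi)\in\Z$. A place with $a(P)=0$ is tied. We use the same definition for the primes of any generalised pair. If $M=0$, a prime of a pair is tied exactly when its coefficient is in $\Phi_r$. We may multiply the top form and $\psi$ by the same element of $\KK^*$ without affecting any of these notions.

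\begin{defin}
A \emph{fibration} of a datum is a subfield $\LL\supset\C$, algebraically closed in $\KK$, with a model $G$ of $\KK$ over $\LL$, such that $a\ge0$ at all horizontal places and $a\le1$ at the primes of $G$. It is \emph{tied} if all primes of $G$ are tied.

Let $b$ be the least positive multiple of $r$ with $\psi^b\in\KK^*\LL_\Q$, and choose $\psi_\LL\in\LL_\Q$ with $(\psi/\psi_\LL)^b\in\KK^*$. Fix a top form of $\LL$. For a place $P$ of $\LL$ define $a_\LL(P)$ and $M^\LL_P$ by
$$a_\LL(P)=\min\{a(v)\mid v|_\LL=P\}=1+K_P+M^\LL_P-P(\psi_\LL).$$
\end{defin}

The number $a_\LL(P)$ is the lc threshold of the fibre over $P$, so $M^\LL$ is the moduli part. By the generalised canonical bundle formula \cite[Theorem 1.4]{Fi}, it is a nef $\Q$-Cartier b-divisor. We call $(M^\LL,\psi_\LL)$ the \emph{induced datum}; for it, $b$ takes the role of $r$. If $w$ is tied with multiplicity $\mu$ and $w|_\LL=eP$, then $P$ is tied with multiplicity $\mu e$, because $e\,a_\LL(P)\le a(w)$ and $b\,w(\psi/\psi_\LL)\in\Z$. The construction is transitive in towers of fields.

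\subsection{Varieties of Fano type.}

A $\Q$-factorial variety of Fano type is a Mori dream space \cite{BCHM}. Images of varieties of Fano type under contractions and birational contractions are of Fano type. If a Calabi--Yau model is of Fano type, then finitely many given places with $a<1$ can be extracted on a $\Q$-factorial model of Fano type. For these facts see \cite[Section 2]{Bi1}.

\begin{lem}\label{base}
Let $X$ be a model of $\KK$ of Fano type, and let $\LL$ be algebraically closed in $\KK$. Let $G$ be a model of $\KK$ over $\LL$ whose primes are all primes of $X$. Then $G$ is of Fano type, and $\LL$ has a model $Z$ of Fano type whose primes are exactly the places below the vertical primes of $X$.
\end{lem}
\begin{proof}
Choose a model $Z_0$ of $\LL$ on which all these places are primes. Let $H$ be a general member of the movable system on $X$ induced by a very ample system on $Z_0$. After a small modification of $X$, the divisor $H$ is semiample and defines a contraction $X\to Z$. Since $H$ is vertical, the sections of its multiples have no poles on $G$, so they lie in $\LL$. Hence $Z$ is a model of $\LL$. A vertical prime of $X$ is not in the base locus of the movable system and maps onto a divisor of $Z_0$, so it maps onto a divisor of $Z$. Finally, $G$ is a birational contraction of the generic fibre of $X\to Z$.
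\end{proof}

\subsection{Boundedness results.}

By a \emph{Mori fibre} $F$ we mean the generic fibre of a $\Q$-factorial klt Mori fibre space. Put $n=\dim F$.

\begin{description}
\item[(B1)] There is a bounded $N$ such that if $X$ is a $\Q$-factorial Calabi--Yau model of Fano type and $B_0\le B_X$ has coefficients in $\Phi_1$, then there is $\Lambda\ge B_0$ with $(X,\Lambda)$ lc and $N(K_X+\Lambda)\sim0$. This is \cite[Theorem 1.7]{Bi1}, applied after a $-(K_X+B_0)$-MMP.

\item[(B2)] Let $(Z,B+M)$ be projective, $\Q$-factorial and generalised $\epsilon$-lc, with $1/\epsilon$ bounded. If $l$ is a positive integer and $l(K_Z+B+M_Z)$ is integral and big, then a bounded multiple of this divisor defines a birational map. This is \cite[Theorem 1.1]{Bi3}, applied on a minimal model \cite[Lemma 4.4]{BZ}.

\item[(B3)] Let $\Theta$ be a boundary on $F$ with coefficients in a fixed DCC set, and let $\lambda>0$ be small in terms of this set and $n$. If $(F,(1-\lambda)^2\Theta)$ is klt log Fano, then $(F,\Theta)$ is lc and $-(K_F+\Theta)$ is nef. This follows from the ACC for lc thresholds and the global ACC \cite[Theorems 1.1 and 1.5]{HMX2}.

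\item[(B4)] Let $F$ be $\epsilon$-lc with $1/\epsilon$ bounded. By \cite{Bi2}, a bounded multiple $H$ of $-K_F$ is very ample, $H^n$ is bounded, and $1/\mathrm{lct}(F;D)\lesssim\deg D:=D\cdot H^{n-1}$ for every $D>0$. An integral divisor of degree zero has a bounded multiple which is principal, because its cyclic cover is again an $\epsilon$-lc Fano variety and so has bounded volume. Hence every integral divisor has a bounded multiple which is linearly equivalent to a multiple of $H$.

\item[(B5)] Let $(F,S_1+\dots+S_k)$ be lc, with $S_i$ distinct primes. Then $S_1\cap\dots\cap S_j$ is empty for $j>n$. For $j\le n$ it has pure codimension $j$, and at its generic points the pair is an abelian quotient of an snc pair \cite[18.22--18.23]{K+}. At such a point each $\xi\in\Z_{>0}^j$ gives an integral monomial valuation $v_\xi$ with $v_\xi(S_i)=\xi_i$, whose log discrepancy on $F$ is $\sum\xi_i$.

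If $k>n$, multiples of $S_1,\dots,S_{n+1}$ define a finite map to $\PP^n$. The torus-invariant form pulls back to a section of $K_F+S_1+\dots+S_{n+1}$. So $k\le n+1$ whenever $-(K_F+\sum S_i)$ is nef.
\end{description}

\section{Bounding the index and the moduli part.}

We prove the following two theorems together.

\begin{theo}\label{index}
For every $d\ge1$ there is $\epsilon_d>0$ with the following property. Let $X$ be a $d$-dimensional Calabi--Yau model of Fano type for a datum of type $(r,R)$. Let $\FF$ be a finite set of primes $E$ of $X$ with $0<a(E)\le\epsilon_d$, and assume that all other primes of $X$ are tied. Then there are a positive multiple $m\lesssim R^{2^d}$ of $r$ and an element $\eta\in\psi^m\KK^*$ such that
$$D(\eta)\ge0\ \text{ for all primes }D\notin\FF\text{ of }X,\qquad E(\eta)+m\,a(E)>0\ \text{ for }E\in\FF.$$
\end{theo}

We call $\eta$ a \emph{solution of degree $m$}. If $\psi^m\in\KK^*$, then $\eta=1$ is a solution. If $\FF=\emptyset$ there is no other, so in that case the theorem bounds the index.

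\begin{theo}\label{moduli}
Consider a tied fibration of a datum of type $(r,R)$, with fibre $G$ of Fano type and of dimension $f\ge1$. Then the induced datum has type $(b,R')$ with $R'\lesssim R^{2^f}$.
\end{theo}

\subsection{From the index to the moduli part.}\label{sub}

We assume Theorem \ref{index} in dimension $f$ and prove Theorem \ref{moduli} in relative dimension $f$. The case $\LL=\C$ is immediate. Otherwise fix a place $P$ of $\LL$ with uniformiser $t$. We work over its valuation ring, spreading out in order to run the MMP. Multiplying $\psi$ and $\psi_\LL$ by a power of $t$, we may assume that $a_\LL(P)=0$. It is then enough to find a multiple $m\lesssim R^{2^f}$ of $r$ with
\begin{equation}\label{goal}
\psi^m\in\chi\KK^*,\qquad\chi\in\LL_\Q,\qquad P(\chi)\in\Z.
\end{equation}

{\bf Step I - A plt model.} Take a log resolution $Y$, projective over the valuation ring, on which $M$ descends and whose generic fibre maps to $G$. The coefficients of $B_Y$ are at most one, with equality at some vertical component. Since $G$ is of Fano type, we may assume that $K_Y+\Theta+H\sim_\Q0$ with $H$ ample, where the horizontal coefficients of $\Theta$ are less than one and are non-negative at the primes of $G$. All supports may be taken snc.

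Put $\Gamma=(1-\epsilon)B_Y+\epsilon\Theta+c\dv t$, with $c$ chosen so that the largest vertical coefficient is one. For small $\epsilon>0$ it is attained at a component $E$ with $B_E=1$. The divisor $H'=(1-\epsilon)M_Y+\epsilon H$ is ample. Moving a small multiple of $E$ from $H'$ to $\Gamma$ and decreasing $c$, we make $E$ the only component of $\Gamma$ with coefficient one.

Choose $J\ge0$ whose components are the horizontal primes not on $G$ and the vertical primes other than $E$, such that $\Gamma+J\ge0$ and $\round{\Gamma+J}=E$. For general $H'$ the pair $(Y,\Gamma+J+H')$ is plt, and $K_Y+\Gamma+J+H'\sim_\Q J$. Let $Y'$ be its minimal model \cite{BCHM}. The horizontal part of $J$ is contracted because it is exceptional over $G$. What remains is nef, vertical and does not contain $E$, so it vanishes too.

Thus the primes of $Y'$ are $E$ and the primes of $G$. The pair $(Y',E)$ is plt and $Y'$ is of Fano type over the base. The transform of $H'$ is big on $E$, so $E$ is of Fano type over the residue field.

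{\bf Step II - Adjunction.} Let $r'\le R$ be the least positive multiple of $r$ with $r'M_E\in\Z$. Choose $g\in\KK^*$ with $E(g)=1$, and replace $(M,\psi)$ by $(M-M_E\dv g,\psi g^{-M_E})$. This affects neither $B$ nor the validity of \eqref{goal} for $r'\mid m$. Choose the top form with a simple pole along $E$, so that $E(\psi)=0$.

Generalised adjunction gives a datum $(M|_E,\psi|_E)$ with Calabi--Yau model $E$. It has type $(r',R)$, since a multiple of $r$ that makes the original $M_Y$ Cartier at a point of $E$ is divisible by $r'$.

Let $Q$ be a prime of $E$. At its generic point $Y'$ has a cyclic quotient singularity, say of order $n$. For a horizontal prime $D$ let $k_D/n$ be the coefficient of $Q$ in $D|_E$, so that $k_D\in\Z_{\ge0}$. By \cite[Chapter 16]{K+} and \cite[Section 4]{BZ}, the log discrepancy $a_E$ of the new datum satisfies
$$0\le a_E(Q)\le\frac{1-\sum B_Dk_D}{n},\qquad\text{and}\qquad Q(\psi|_E)=\frac{\sum D(\psi)k_D}{n}.$$
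Call $D$ \emph{heavy} if $r'D(\psi)\notin\Z$. Its multiplicity $\mu_D$ is then at least two, and $B_D\ge1-1/\mu_D$. So the sum of the $k_D$ over heavy $D$ is at most two. If it is zero or one, then $Q$ is tied with multiplicity $n$ or $n\mu_D$. If it is two, then $a_E(Q)=0$, so $Q$ is again tied, and the heavy $D$ through $Q$ have $\mu_D=2$.

Theorem \ref{index} gives a multiple $m\lesssim R^{2^f}$ of $r'$ such that $m\dv(\psi|_E)$ is principal over the algebraic closure of the residue field, and hence over the residue field. Every heavy $D$ contains some $Q$, so the formula for $Q(\psi|_E)$ shows that $L=2m\dv\psi$ is integral on $Y'$.

{\bf Step III - Lifting.} Since $L|_E$ is integral, $L$ is Cartier at the generic point of every $Q$. The sheaves $\OO(L)$ and $\OO(L-E)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM}, so their quotient is $\OO_E(L|_E)\cong\OO_E$. Kawamata--Viehweg vanishing gives $H^1(Y',\OO(L-E))=0$. Hence $L+\dv\varphi$ is effective and does not contain $E$, for some $\varphi\in\KK^*$. Being numerically trivial, it is zero. So $\chi=\psi^{2m}\varphi$ lies in $\LL_\Q$ and $P(\chi)=0$. This proves \eqref{goal} for $2m$. \qed

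\subsection{The inductive step.}

We prove Theorem \ref{index} in dimension $d\ge1$, assuming it in smaller dimensions. We may take $X$ to be $\Q$-factorial. Let $N$ be as in (B1), and choose $\epsilon_d\le1/(N+1)$ and no larger than the previous constants. For $D\notin\FF$ let $\mu_D$ be the least multiplicity of $D$. We call the integral valuations $w=\mu_DD$ the \emph{constraints}. We may replace $(r,R)$ by $(Cr,CR)$ at any time.

{\bf Step I - Descent.} \emph{It suffices to find a tied fibration $(\LL,G)$ with $0<f=\dim G<d$ such that each prime of $G$ is a prime of $X$ or has $a<1$.}

Indeed, extract the missing primes of $G$ and let $Z$ be given by Lemma \ref{base}. It is a Calabi--Yau model for the induced datum, which has type $(b,CR^{2^f})$ by \S\ref{sub}. Let $\FF_Z$ be the set of primes of $Z$ that are not tied. Only members of $\FF$ lie above them, so $0<a_\LL\le\epsilon_d$ on $\FF_Z$. By induction there is a solution $\eta$ on $Z$ of degree $m\lesssim(R^{2^f})^{2^{d-f}}=R^{2^d}$.

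This $\eta$ is also a solution on $X$. Its order is zero at the horizontal primes and non-negative at the primes above tied primes. If $E|_\LL=eP$ with $P\in\FF_Z$, then $E(\eta)+m\,a(E)\ge e(P(\eta)+m\,a_\LL(P))>0$.

{\bf Step II - Dilution.} Apply (B1) to $\sum(1-\frac1{\mu_D})D+\sum_{E\in\FF}(1-\frac1{N+1})E$. Write $K_X+\Lambda=\dv\psi_0$ with $\psi_0^N\in\KK^*$, and let $A\ge0$ be the log discrepancy of $(X,\Lambda)$. Then $A(E)=0$ for $E\in\FF$, and $A(w)\le1$ for every constraint $w$.

To \emph{dilute} by a bounded positive integer $n$ is to replace
$$(\psi,\ M,\ a,\ r,\ R)\quad\text{by}\quad\big(\psi^{1/n}\psi_0^{1-1/n},\ \tfrac1nM,\ \tfrac1na+(1-\tfrac1n)A,\ Nnr,\ NnR\big).$$
This preserves the hypotheses, with the same constraints. A solution of degree $m$ for the new datum is a solution of degree $m/n$ for the old one. So we may dilute a bounded number of times. Note that valuations with $A=0$ and $a\lesssim1$ have $a<1$ after a suitable dilution.

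{\bf Step III - Frames.} A \emph{frame of rank $t$} is a purely transcendental presentation $\KK=\LL(u_1,\dots,u_t)$ satisfying the two conditions below. Here $T=\operatorname{Spec}\LL[u_1^{\pm1},\dots,u_t^{\pm1}]$, and $\xi\in\Q^t$ also denotes the horizontal monomial valuation with $\xi(u_i)=\xi_i$.
\begin{description}
\item[(F1)] Every prime $D$ of $T$ is a prime of $X$, with $A(D)=1$ and $rD(\psi)\in\Z$.
\item[(F2)] $a(\pm e_i)\lesssim1$ for the standard basis $e_1,\dots,e_t$ of $\Z^t$.
\end{description}
These conditions survive dilution, and $\LL=\KK$ is a frame of rank zero. Given a frame, we will find either a solution or a frame of larger rank. The second alternative occurs at most $d$ times, so this proves the theorem.

For a place $P$ of $\LL$ let $(\xi,P)$ be the monomial valuation extending $P$ with values $\xi$ on $u$. For any valuation $v$ let $\bar v$ be the monomial valuation that agrees with $v$ on $\LL$ and on $u$. It may be trivial, and then we put $a(\bar v)=A(\bar v)=0$.

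Take the top form to be $\dlog u_1\wedge\dots\wedge\dlog u_t\wedge\omega$, with $\omega$ a top form of $\LL$. By (F1), $\psi_0$ is a rational monomial in $u$ times an element of $\LL_\Q$. The monomial is trivial, because $A(\xi)\ge0$ for all $\xi$. Hence
$$A(\xi)=0,\qquad A(\xi,P)=A_\LL(P):=1+K_P-P(\psi_0)\in\tfrac1N\Z.$$
By Lemma \ref{aux} below, after a dilution we have $a(e_1)+\dots+a(e_t)+a(-\sum e_i)<1$ and $a(\bar v)\le a(v)$ for all $v$. Choose $\lambda$ as in (B3) for the set $\frac1N\Z\cap[0,1]$ and all $n\le d$, with $1/\lambda$ an integer greater than one. Dilute once more by $1/\lambda$. The two properties just obtained persist, and in addition
\begin{equation}\label{dil}
a(\bar w)\le(1-\lambda)A(\bar w)+\lambda\qquad\text{for every constraint }w.
\end{equation}

By (F1) we can write $\psi=\varphi^{1/r}u^{-x}\psi_1$ with $\varphi\in\KK^*$, $x\in\Q^t$ and $\psi_1\in\LL_\Q$. Replacing $x$ by $\theta$ in this expression gives a datum with log discrepancy
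$$a_\theta(v)=a(v)+\langle v(u),\theta-x\rangle.$$
The function $\xi\mapsto a(\xi)$ is piecewise linear, and convex by Lemma \ref{aux}. So
$$Q=\{\theta\in\mathbb{R}^t\mid a_\theta(\xi)\ge0\text{ for all }\xi\}$$
is a polytope containing $x$. Its width in the direction $\xi$ is $\wid(\xi)=a(\xi)+a(-\xi)$. If $q$ is a vertex, then $a_q(\xi)=0$ on an open cone. For integral $\xi$ in this cone $\langle\xi,q\rangle+M_\xi\in\frac1r\Z$, so $q$ is $(r,R)$-rational by (D2).

Choose vertices $q_i$ spanning a simplex of maximal volume in the affine span of $Q$. Choose multiples $R_i\in(R/2,R]$ of $r$ with $R_iq_i\in\Z^t$. Put $m_0=\sum R_i\lesssim R$ and $\sigma=\sum R_iq_i/m_0$. The barycentric coordinates of any point of $Q$ have absolute value at most one. Therefore
\begin{equation}\label{centre}
\max_Qh\lesssim h(\sigma)\qquad\text{for every affine function }h\ge0\text{ on }Q.
\end{equation}

For rational $\theta\in Q$ we have $a_\theta(v)\ge a_\theta(\bar v)$ for all $v$. It follows that $(\LL,\PP^t_\LL)$ is a fibration of the corresponding datum. Hence the b-divisor $M^\theta$ of $\LL$ defined by
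$$\alpha_\theta(P):=\min_\xi a_\theta(\xi,P)=1+K_P+M^\theta_P-P(\psi_1)$$
is nef.

{\bf Step IV - Relations.} A \emph{relation} is a non-zero $\xi\in\Z^t$ with $\wid(\xi)\lesssim1$ and $Cr\langle\xi,x\rangle\in\Z$. \emph{If there is a relation, then there is a solution.}

To see this, change basis so that $\xi=\mu e_1$. Suppose first that $d>1$. After enlarging $r$ and diluting, the places $\pm e_1$ are tied with multiplicity $\mu$ and have $a<1$. So Step I applies to the line $\PP^1$ over $\LL(u_2,\dots,u_t)$. Now let $d=1$. If $Q=\{x\}$, then $x$ is $(r,R)$-rational. Otherwise $Q$ has length at least $r/R^2$ by (D1), so $r\mu\lesssim R^2$. In both cases $\psi^m\in\KK^*$ for some multiple $m\lesssim R^2$ of $r$.

Suppose that a horizontal constraint $w$ has $\langle w(u),\sigma-x\rangle<0$. Then $\xi=w(u)$ satisfies $r\langle\xi,x\rangle\in\Z$ and $a_\sigma(\xi)<a(\xi)\le a(w)\le1$. By \eqref{centre} it is a relation. So we may assume that
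\begin{equation}\label{hor}
\langle w(u),\sigma-x\rangle\ge0\quad\text{and}\quad a_\sigma(E)>0
\end{equation}
for all horizontal constraints $w$ and all horizontal $E\in\FF$. The second inequality follows from \eqref{centre} and $a_x(E)>0$. If $\LL=\C$, then $u^{m_0(\sigma-x)}$ is a solution. So we assume that $\LL\ne\C$.

{\bf Step V - The base of the frame.} For a place $P$ of $\LL$, let $V_P$ be the set of valuations $v=w/e$, where $w$ is a constraint with $w|_\LL=eP$. For $v\in V_P$ put
$$\gamma(v)=\alpha_\sigma(P)-\langle v(u),\sigma-x\rangle.$$
Then
\begin{equation}\label{gam}
\gamma(v)\le a(\bar v)\le\frac1e,\qquad\gamma(v)-M^\sigma_P\in\frac1{em_0}\Z.
\end{equation}
Indeed, the last difference is congruent modulo $\Z$ to $v(\varphi)/r-v(\psi)-\langle v(u),\sigma\rangle$.

Put $m_1=(2/\lambda)!\,m_0$, and choose $\beta_P\in[\lambda/2,\lambda]$ with $m_1(\beta_P-M_P^\sigma)\in\Z$. Define $\Gamma_P$ by
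$$1-\Gamma_P=\max\big(\{\beta_P\}\cup\gamma(V_P)\big).$$
We call $P$ \emph{capped} if the maximum equals $\beta_P$. Otherwise we fix $v_P\in V_P$ attaining it; by \eqref{gam} it has $e<2/\lambda$.

The coordinate hyperplanes of $\PP^t_\LL$ have $a<1$, so they can be extracted. Thus Lemma \ref{base} gives a model $Z$ of $\LL$ of Fano type. Almost all primes of $Z$ have $\Gamma_P=0$, and all places exceptional over $Z$ are capped. Let $\tilde Z\to Z$ be a log resolution on which $M^\sigma$ descends. On $\tilde Z$ the coefficients of $\Gamma$ lie in $[0,1-\lambda/2]$, and $m_1(K+\Gamma+M^\sigma)$ is integral.

Put $\Lambda_\LL=\sum(1-A_\LL(P))P\sim_\Q-K$. Let $\Theta$ be obtained from $\Lambda_\LL$ by raising the coefficient of every capped prime to one. For uncapped $P$ we have $A_\LL(P)\le A(v_P)\le1$, so $\Theta\ge0$. By \eqref{dil} and \eqref{gam}, $\Gamma\ge(1-\lambda)\Theta$. The divisor $\Theta$ is big on $\tilde Z$, because $-K_Z$ is big and $\Theta$ contains all the exceptional divisors.

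Suppose that $K+(1-\lambda)(\Gamma+M^\sigma)$ is pseudo-effective on $\tilde Z$. Then $K+\Gamma+M^\sigma$ is big. By (B2) there are a multiple $m\lesssim R$ of $m_1$ and $\zeta\in\psi_1^m\LL^*$ such that
$$P(\zeta)+m\,\alpha_\sigma(P)\ge m(1-\Gamma_P)\qquad\text{for all primes }P\text{ of }\tilde Z.$$
We claim that $\eta=\zeta u^{m(\sigma-x)}$ is a solution. The horizontal conditions are \eqref{hor}. For $v\in V_P$ we have $v(\eta)\ge m(1-\Gamma_P-\gamma(v))\ge0$. For $E\in\FF$ with $E|_\LL=eP$ we have
$$E(\eta)+m\,a(E)=eP(\zeta)+m\,a_\sigma(E)\ge em(1-\Gamma_P)>0.$$

In the remaining case, an MMP for $K+(1-\lambda)(\Gamma+M^\sigma)$ ends with a Mori fibre space \cite[Lemma 4.4]{BZ}. Let $F$ be its generic fibre, of dimension $n\ge1$ over a field $\LL_2$. It is $\lambda$-lc, so (B4) applies, and $\deg(\Gamma+M^\sigma)\lesssim1$ on $F$. By (B3), $\deg\Theta\le\deg(-K_F)=\deg\Lambda_\LL$. Hence $\Theta=\Lambda_\LL$ on $F$. Let $S_1,\dots,S_k$ be the components of coefficient one. Then $k\le n+1$ by (B5), and all other primes of $F$ are uncapped.

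{\bf Step VI - Coordinates over $F$.} To each prime $P$ of $F$ we attach a valuation $\nu_P=(\xi_P,P)$.

If $P$ is not one of the $S_j$, put $\nu_P=\bar v_P$, and write $v_P=w/e$. By \eqref{gam},
$$1-\Gamma_P\le a(\nu_P)\le1,\qquad a_\sigma(\nu_P)-\alpha_\sigma(P)=a(\nu_P)-\gamma(v_P)\le\Gamma_P.$$
Either $\bar w=w$, or $A(\bar w)<A(w)\le1$ by Lemma \ref{aux} and then $a(\bar w)<1$ by \eqref{dil}. So the place underlying $\nu_P$ has $a\le1$ and $A\le1$, and it is a prime of $X$ or has $a<1$.

If $P=S_j$, use Lemma \ref{aux} to choose $\xi_P\in\Z^t$ with $a_\sigma(\nu_P)-\alpha_\sigma(P)\lesssim1$.

For rational $\theta\in Q$ consider
\begin{align*}
h(\theta)&=\deg M^\theta+\sum_P\big(a_\theta(\nu_P)-\alpha_\theta(P)\big)\deg P\\
&=\deg(-K_F)+\sum_P\big(a_\theta(\nu_P)-1\big)\deg P.
\end{align*}
The first line shows that $h\ge0$ and $h(\sigma)\lesssim1$. The second shows that $h$ is affine, with linear part $\xi=\sum\xi_P\deg P$. By \eqref{centre} we get $\wid(\xi)\lesssim1$ and $h(x)\lesssim1$. The latter gives $a(\nu_{S_j})\lesssim1$ for all $j$.

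The $\xi_P$ have a bounded common denominator, and
\begin{equation}\label{int}
P(\psi_1)-\langle\xi_P,x\rangle\in\tfrac1{Cr}\Z\qquad\text{for }P\notin\{S_1,\dots,S_k\}.
\end{equation}
If $k=0$, taking degrees gives $Cr\langle\xi,x\rangle\in\Z$. Then a bounded multiple of $\xi$ is a relation unless $\xi=0$. If $k>0$, we subtract $\xi/\deg S_1$ from $\xi_{S_1}$, which keeps $a(\nu_{S_1})$ bounded by Lemma \ref{aux}. So in all cases we may assume that $\sum\xi_P\deg P=0$.

By (B4) there are bounded positive integers $c,c_j$ and functions $g_i,y_j\in\LL^*$ with
$$\dv g_i=-c\sum_P(\xi_P)_iP\quad(1\le i\le t),\qquad\dv y_j=c_jS_j-c_1S_1\quad(2\le j\le k),$$
where each $c_jS_j$ is Cartier. Put $z_i=u_i^cg_i$, so that $\nu_P(z_i)=0$ for all $P$. Let $Y$ be the normalisation of $(\PP^1)^t\times F$ in $\KK$, where the $z_i$ are the coordinates on $(\PP^1)^t$.

A monomial valuation of $\LL(z)$ has a unique extension to $\LL(u)$, because the Galois group fixes the monomial extension. So the primes of $Y$ are the primes of $T$, the places $\pm e_i$, and the places underlying the $\nu_P$. Those given by $\pm e_i$ and $\nu_{S_j}$ have $A=0$ and $a\lesssim1$.

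{\bf Step VII - Conclusion.} There are two cases.

\emph{Case 1 $(k\le n)$.} Let $F'$ be the normalised graph of $(1:y_2:\dots:y_k)$, with $F'=F$ if $k\le1$. Define $Y'$ from $F'$ as $Y$ was defined from $F$. The fibres of $F'\to F$ have dimension at most $k-1$, so each exceptional prime $P$ lies over a generic point of $\bigcap S_j$. By (B5) it is monomial, with weights proportional to the $1/c_j$. Hence $A_\LL(P)=0$ and $P(\Lambda_\LL)\lesssim1$.

The corresponding prime of $Y'$ is a bounded multiple of the monomial valuation $\nu$ over $P$ with $\nu(z)=0$. We have $A(\nu)=0$, and we claim that $a(\nu)\lesssim1$. Let $\Lambda^*$ be the pull-back to $Y$ of $\Lambda_\LL$ plus the toric boundary of $(\PP^1)^t$. By Step VI, every prime $D$ of $Y$ has $a(D)-A(D)\le C\Lambda^*_D$. This says that $M_Y\le\dv(\psi/\psi_0)+C\Lambda^*$. Since $M$ is nef, the negativity lemma extends the inequality to all valuations over $Y$. So $a(\nu)\le C\,P(\Lambda_\LL)\lesssim1$.

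Let $\LL'$ be the algebraic closure of $\LL_2(z,y)$ in $\KK$, and let $G$ be the generic fibre of $Y'$ over $\LL'$. Then $\dim G>0$ because $k\le n$. Write
$$\psi=\varphi^{1/r}z^{-x/c}\chi,\qquad\chi=g^{x/c}\psi_1.$$
Multiply $\chi$ by rational powers of the $y_j$ so that it has order zero along $S_2,\dots,S_k$. The divisor of the product has degree zero, so by \eqref{int} all its coefficients lie in $\frac1{Cr}\Z$. By (B4), we obtain $\psi^{Cr}\in\KK^*\LL'_\Q$.

If $\LL'=\C$, then $\eta=1$ is a solution. Otherwise, after enlarging $r$ and diluting, every prime of $G$ is tied with multiplicity one, and it is a prime of $X$ or has $a<1$. Step I applies.

\emph{Case 2 $(k=n+1)$.} By (B5), $(z,y)$ defines a finite map $Y\to(\PP^1)^t\times\PP^n$. The crepant boundary $\Lambda_Y$ is effective and contains the reduced preimage $\partial Y$ of the toric boundary. The invariant form pulls back to a section of $K_Y+\partial Y$, and $K_Y+\partial Y\le K_Y+\Lambda_Y\sim_\Q0$. So $\Lambda_Y=\partial Y$ and the section has no zeros.

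By purity, $T'=Y\setminus\partial Y$ is a finite \'etale cover of a torus, so it is geometrically a torus. The $z_i$ and $y_j$ span a subgroup of finite index in its characters. Thus the Galois action on characters is trivial, and $T'$ is a split torus over $\LL_2$ by Hilbert's Theorem 90.

All primes of $T'$ have $A=1$. If such a prime underlies $\nu_P$, with $v_P=w/e$, then $1\le A(\bar w)\le A(w)\le1$. So the prime equals $\bar w=w$. This proves (F1) for $T'$.

The valuations $\pm e_i$ and $c\nu_{S_j}$ are integral cocharacters of $T'$ with $a\lesssim1$. They span the cocharacters over $\Q$, and $\sum\nu_{S_j}/c_j=0$. By convexity the seminorm $a(\xi)+a(-\xi)$ is bounded on them, and hence on some basis of the lattice. This proves (F2). We have found a frame of rank $t+n$, and the proof is complete. \qed

\subsection{Auxiliary Lemma.}

\begin{lem}\label{aux}
Assume \textup{(F1)}, and put $s=a(e_1)+\dots+a(e_t)+a(-\sum e_i)$.
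\begin{enumerate}
\item $A(\bar v)\le A(v)$, with equality only if $v=\bar v$.
\item $(a-A)(\bar v)-(a-A)(v)\le s\,(A(v)-A(\bar v))$.
\item $a(\xi+\xi')\le a(\xi)+a(\xi')$ and $a(\xi+\xi',P)\le a(\xi,P)+a(\xi')$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\omega$ to be a wedge of logarithmic differentials, with log order zero at $v|_\LL$ if $v$ is vertical. Then $\delta=A(v)-A(\bar v)$ is the log order at $v$ of $\Omega=\dlog u_1\wedge\dots\wedge\dlog u_t\wedge\omega$. A wedge of logarithmic differentials has non-negative log order. This applies to $\Omega$ and to $(u_i\partial_ig/g)\Omega$, where $\partial_i=\partial/\partial u_i$. Hence $\delta\ge0$ and $v(u_i\partial_ig)\ge v(g)-\delta$.

Let $g\in\LL[u]$. By interpolation, each term of $g$ is obtained by applying to $g$ a polynomial in the operators $u_i\partial_i$, with rational coefficients and of degree at most $\deg g$. Therefore
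\begin{equation}\label{poly}
0\le v(g)-\bar v(g)\le\delta\deg g,
\end{equation}
which proves (1).

For (2) and (3), fix the finitely many places involved. Take a smooth model on which $M$ descends and on which these places and the primes of $T$ are primes. Let $H$ be an effective ample divisor not containing the fixed places, and let $g_H$ be its equation on $T$. For rational $\epsilon>0$ choose $h\in\KK_\Q$ such that $M+\epsilon H+\dv h$ is effective and does not contain them either. Then $g=h\,g_H^\epsilon\,\psi/\psi_0$ has no poles on $T$, so it is a root of a Laurent polynomial. At the fixed places we have
$$(a-A)(v)=-v(g)+\epsilon\,v(g_H).$$
Letting $\epsilon\to0$, we see that it suffices to prove (2) and (3) with $-v(g)$ in place of $(a-A)(v)$, for a Laurent polynomial $g$. Then (3) is clear. Multiplying $g$ by a monomial, we may assume that $e_i(g)=0$ for all $i$. Then $s=\deg g$, and (2) is \eqref{poly}.
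\end{proof}

\section{Iitaka fibrations in Kodaira codimension one.}

Let $(X,\Delta)$ be as in Theorem \ref{all}, with $\kappa<d$. Passing to a log resolution as in the introduction, we assume that the Iitaka fibration is a morphism. Let $\LL$ be the function field of its base.

Suppose that the generic fibre has a good minimal model $(G,\Delta_G)$. Choose $\psi\in\KK_\Q$ with $K_G+\Delta_G=\dv\psi$, and put $M=0$. This is a datum of type $(r,r)$, and $(\LL,G)$ is a tied fibration. The horizontal part of $K_X+\Delta-\dv\psi$ is effective and is contracted on $G$. So $\varphi\in\KK^*$ is a section of $\round{m(K_X+\Delta)}$ on the generic fibre if and only if $\zeta=\varphi\psi^m$ lies in $\LL_\Q$. In particular, the two meanings of $b$ agree.

\begin{lem}\label{iit}
If the induced datum has type $(b,R)$, then $|\round{m(K_X+\Delta)}|$ induces the Iitaka fibration for every multiple $m$ of $b$ with $m\ge CR^{2^{\kappa+1}+1}/b$.
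\end{lem}
\begin{proof}
Let $b\mid m$ and $\zeta\in\psi_\LL^m\LL^*$, and let $w$ be a prime of $X$ with $w|_\LL=eP$. The function $\varphi=\zeta\psi^{-m}$ is a section along $w$ exactly when
$$P(\zeta)+m\,a_\LL(P)\ge m\gamma(w),\qquad\gamma(w):=a_\LL(P)-\frac{a(w)}e+\frac{1-\Delta_w}e.$$
Since $(X,\Delta)$ is lc, a global section has $v(\zeta)+m\,a(v)\ge0$ for all $v$. So it also satisfies $P(\zeta)+m\,a_\LL(P)\ge0$ for all $P$.

Let $1-\Gamma_P$ be the largest of $0$ and the numbers $\gamma(w)$ with $w$ above $P$. Take a smooth model $Z$ of $\LL$ on which $M^\LL$ descends, $\Gamma$ has snc support, and all places below vertical primes of $X$ are primes. Then $\varphi\mapsto\zeta\psi_\LL^{-m}$ is an isomorphism
$$H^0(X,\round{m(K_X+\Delta)})\cong H^0(Z,\round{m(K_Z+\Gamma+M^\LL_Z)}).$$
In particular $K_Z+\Gamma+M_Z^\LL$ is big.

Suppose that $1-\Gamma_P=\gamma(w)$, and write $\Delta_w=1-k/(r\mu)$ with $0\le k\le r$. Then $1-\Gamma_P\le1/(\mu e)$, and the coefficient of $P$ in $K_Z+\Gamma+M_Z^\LL$ is
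$$\frac{K_w+\Delta_w-w(\psi/\psi_\LL)}{e}\in\frac1{b\mu e}\Z.$$
So $(Z,\Gamma+M^\LL)$ is generalised lc and all its primes are tied. The lemma follows from Theorem \ref{bir} below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
The generic fibre $G$ is a conic, or a curve of genus one with $\Delta_G=0$. In both cases $r(K_G+\Delta_G)\sim0$, so $b=r$. The induced datum has type $(r,Cr^2)$. This follows from Theorem \ref{moduli} in the first case and from Kodaira's formula in the second. Lemma \ref{iit} gives the exponent $2(2^d+1)-1=2^{d+1}+1$.
\end{proof}

\section{Iitaka fibrations in arbitrary Kodaira codimension.}

The following three results are used only in this section.
\begin{description}
\item[(R1)] A projective lc pair with pseudo-effective log canonical divisor has a good minimal model. This is due to OpenAI and to Hu, Ji and Liu; see \cite[Section 1]{HLS}. It applies to generic fibres as well, by compactifying and adding the pull-back of a sufficiently ample divisor on the base.
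\item[(R2)] Let $G$ be a projective klt variety over a function field, with $K_G\sim_\Q0$. Then $pK_G\sim0$ for a bounded $p$. If the moduli b-divisor is defined by a trivialisation of $pK_G$, then a bounded multiple of it is integral \cite[Theorems 1.6 and 1.8]{HLS}; see also \cite{OA1}.
\item[(R3)] Let $(G,\Delta_G)$ be a geometrically connected projective lc pair over a function field $k$, with $K_G+\Delta_G\sim_\Q0$. Then the field of constants of each component of $\round{\Delta_G}$ has bounded degree over $k$ \cite{Bi4,OA2}.
\end{description}

\begin{theo}\label{lcfib}
Consider a tied fibration of relative dimension $f$ of a datum of type $(r,r)$ with $M=0$. Then the induced datum has type $(b,R)$ with $R\lesssim r^{2^f}$.
\end{theo}
\begin{proof}
We use induction on $f$, the case $f=0$ being trivial.

\emph{Case 1: $(G,B_G)$ is klt.} If $B_G=0$, then (R2) gives $R\lesssim r$. Otherwise take $G$ to be $\Q$-factorial and apply (R1) to $(G,(1+\epsilon)B_G)$. After a birational contraction of $G$, the divisor $B_G$ is semiample and defines a contraction $G\to G_1$ with $\dim G_1>0$. The generic fibre of this contraction has zero boundary. So by (R2) the datum induced on the function field of $G_1$ has type $(b_1,Cr)$, and $(\LL,G_1)$ is a tied fibration of it. Since $-K_G$ is the pull-back of an ample divisor, $G_1$ is of Fano type \cite[Theorem 0.2]{Am}. Now apply Theorem \ref{moduli}.

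\emph{Case 2: $(G,B_G)$ is not klt.} As in \S\ref{sub}, fix $P$ and normalise $\psi$ so that $a_\LL(P)=0$. We have to prove \eqref{goal}. If $\LL=\C$, the same argument works with all reference to $P$ omitted.

Take a log resolution over the valuation ring, and raise to one the coefficients of all vertical primes and of all primes exceptional over $G$. By \cite[Theorem 1.1]{HX1}, applied after subtracting a small multiple of the fibre, an MMP ends with a good minimal model. As in \S\ref{sub}, it contracts exactly the primes whose coefficients were raised. We obtain a crepant $\Q$-factorial dlt model whose reduced boundary contains the whole special fibre and a horizontal prime $W$. Replace $G$ by the generic fibre of this model.

Let $\LL'$ be the field of constants of $W$ over $\LL$. Let $P'$ be a place of $\LL'$ above $P$, with ramification index $e$. By (R3), $e\lesssim1$. Choose the top form with a simple pole along $W$. By the computation in Step II of \S\ref{sub}, adjunction gives a tied fibration over $\LL'$ of relative dimension $f-1$. Its lc threshold at $P'$ is zero, since the special fibre lies in the reduced boundary. By induction there is a multiple $m\lesssim r^{2^{f-1}}$ of $r$ with
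$$(\psi|_W)^m=\varphi_W\chi',\qquad\varphi_W\in\C(W)^*,\quad\chi'\in\LL'_\Q,\quad P'(\chi')\in\Z.$$

Let $k$ be the order of $\psi^m$ modulo $\KK^*\LL_\Q$, and write $\psi^{mk}=\varphi\chi$ with $\varphi\in\KK^*$ and $\chi\in\LL_\Q$. Then $\varphi|_W=c\,\varphi_W^k$, where $c=\chi'^k/\chi$ lies in $\LL'^*$. In particular $eP(\chi)\in\Z$, so \eqref{goal} holds for $mke$.

It remains to bound $k$. Let $s$ be a new variable, and consider the cover of $G_{\LL(s)}$ given by a $k$-th root of $s\varphi$. It is geometrically irreducible by the minimality of $k$. Its ramification index over a prime $D$ is the denominator of $mD(\psi)$, which divides the multiplicity of $D$. So the crepant boundary on the cover is effective. A prime above $W$ has coefficient one, and its field of constants contains a $k$-th root of $sc$. Hence $k\lesssim1$ by (R3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
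If $\kappa=d$, apply Theorem \ref{bir} with $M=0$ and $R=r$. Otherwise (R1) and Theorem \ref{lcfib} show that Lemma \ref{iit} applies with $r\le b\le R\lesssim r^{2^{d-\kappa}}$. The resulting exponent is $2^{d-\kappa}(2^{\kappa+1}+1)-1=e(d,\kappa)$.
\end{proof}

\section{Birational boundedness for generalised pairs.}

In the next theorem the coefficients of $M$ need not have a small common denominator. We first bound a pseudo-effective threshold, using Theorem \ref{index} in one dimension higher. We then find a controlled multiple of $M$ that gives a birational adjoint system.

\begin{theo}\label{bir}
Let $(Z,B+M)$ be a projective generalised lc pair of dimension $n\ge1$. Assume that $M$ has type $(r,R)$, that all primes of $Z$ are tied, and that $D=K_Z+B+M_Z$ is big. Then $|\round{mD}|$ is birational for every multiple $m$ of $r$ with $m\ge CR^{2^{n+1}+1}/r$.
\end{theo}
\begin{proof}
Pass to a log resolution on which $M$ descends, giving the exceptional divisors coefficient one. Fix multiplicities $\mu_P$, almost all equal to one, and put
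$$B_0=\sum\Big(1-\frac1{\mu_P}\Big)P,\qquad L=B-B_0+M.$$

{\bf Step I - The threshold.} \emph{There is $\delta\in(0,1]$ with $1/\delta\lesssim R^{2^{n+1}-1}$ such that $K_Z+B_0+(1-\delta)L$ is pseudo-effective.}

Let $\delta$ be the largest number in $(0,1]$ for which this divisor is pseudo-effective. We may assume that $\delta<1$. For rational $\delta'$ slightly larger than $\delta$, an MMP for $K_Z+B_0+(1-\delta')L$ ends with a Mori fibre space. On its general fibre $F$, the divisor $L$ is ample and
$$K_F+B_0+(1-\tau)L=\dv\psi_F$$
for some rational $\tau\in[\delta,\delta')$ and some $\psi_F\in\C(F)_\Q$. By the ACC for generalised lc thresholds \cite[Theorem 1.5]{BZ}, this pair is generalised lc once $\delta'$ is close enough to $\delta$. The restriction of $M$ to $F$ has type $(r,R)$. It suffices to show that $1/\tau\lesssim R^{2^{n+1}-1}$.

Choose a multiple $R_0\lesssim R$ of $r$ with $R_0\ge\max(R,1/\epsilon_{n+1})$. On $\C(F)(u)$ take the top form $\dlog u\wedge\omega_F$, and put
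$$M'_v=\max\{M_{v|_F},\,v(u)/R_0\},\qquad\psi=\psi_F\,u^{\tau/R_0}.$$
For divisible $l$, the b-divisor $lR_0M'$ is the pull-back of the tautological divisor of $\PP(\OO\oplus\OO(lR_0M))$, taken over a model where $M$ descends, with fibre coordinate $u^l$. So $M'$ is nef, and we have a datum of type $(r,R_0)$.

We have $a(v)\ge a(\bar v)$ for all $v$. For a place $P$ of $F$, the function $a(\xi,P)$ is smallest at $\xi=R_0M_P$, where it equals the log discrepancy of $P$ for the pair above. The places $E_0$ and $E_\infty$ at $u=0$ and $u=\infty$ have $a=(1-\tau)/R_0$ and $a=\tau/R_0$. Hence $a\ge0$ everywhere.

Let $\pi\colon W\to F$ be the relative Proj of $\bigoplus_{j\ge0}\bigoplus_{i=0}^j\OO_F(\round{iR_0L})u^i$. The prime of $W$ above a prime $P$ is $e_P\nu_P$, where $\nu_P=(R_0L_P,P)$ and $e_P$ is the denominator of $R_0L_P$. Note that $e_P$ divides $\mu_P$. We have
$$K_W+E_0+E_\infty=\pi^*\Big(K_F+\sum\Big(1-\frac1{e_P}\Big)P\Big),$$
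and the pair on the right is klt log Fano. So $(W,(1-\epsilon)(E_0+E_\infty))$ is klt log Fano for small $\epsilon>0$.

A direct computation gives $a(\nu_P)=1/\mu_P$ and $\nu_P(\psi)=D_P$. So every prime of $W$ other than $E_0$ and $E_\infty$ is tied. Theorem \ref{index}, with $\FF=\{E_0,E_\infty\}$, gives a solution $\psi^m\varphi$ of degree $m\lesssim R^{2^{n+1}}$. The horizontal conditions show that $\varphi$ is a Laurent polynomial in $u$. The condition at $E_\infty$ shows that all its exponents are negative. Let $\varphi_ju^{-j}$ be a non-zero term. Since the $\nu_P$ are monomial,
$$\dv\varphi_j+mD-jR_0L\ge0\qquad\text{on }F.$$
As $D\equiv\tau L$ on $F$, we get $m\tau\ge R_0$, which is the required bound.

{\bf Step II - A multiple of $M$.} Let $B_1$ be obtained from $B_0$ by raising to one the coefficient of every $P$ with $B_P>(B_0)_P$. The number $\mu_P(1-B_P)$ is $(r,R)$-rational, so it is either one or at most $1-1/R$. Hence
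\begin{equation}\label{B1}
B\le B_1\le B_0+R(B-B_0).
\end{equation}
If $(B_1)_P<1$, then $B_P=1-1/\mu_P$, so $r\mu_PM_P\in\Z$.

Let $\lambda$ be given by (B3) for $\Phi_1$. \emph{We claim that $K_Z+(1-\lambda)B_1+NM$ is pseudo-effective for all $N\ge CR^2/r$.}

If not, an MMP leads to a $\lambda$-lc Mori fibre $F$ on which this divisor has negative degree. Put $n'=\dim F$. Let $B_2$ be obtained from $B_1$ by raising to one all coefficients greater than $1-\lambda$. By (B3), $(F,B_2)$ is lc and $\deg(K_F+B_2)\le0$. Since $D$ is big, we get
$$0<\deg M_F\lesssim1/N.$$
Let $S_1,\dots,S_k$ be the components of $\round{B_2}$ on $F$, so that $k\le n'+1$. Put $c_i=M_{S_i}$. By (B4), for the purposes of the claim we may enlarge $r$ and $R$ by a bounded factor so that $r(M_F-\sum c_iS_i)$ is Cartier.

Put $j=\min(k,n')$. We show that $c=(c_1,\dots,c_j)$ is $(r,R)$-rational. We may assume that $j>0$. The ample divisors $S_1,\dots,S_j$ meet, so (B5) provides valuations $v_\xi$. Consider the piecewise linear function
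$$p(\xi)=v_\xi(M_F)-M_{v_\xi}.$$
Approximate $M$ by ample divisors as in Lemma \ref{aux}. On any finite set of $\xi$, this exhibits $p$ as a limit of functions $v_\xi(H)$, with $H$ effective and $\deg H\to\deg M_F$. So $p$ is non-decreasing in each variable, and $p(\xi)\lesssim\deg M_F\sum\xi_i$ by (B4).

Hence $p(\xi)=\langle g,\xi\rangle$ on some open cone near $(1,\dots,1)$, with $0\le g_i\lesssim1/N$. For integral $\xi$ in this cone, $M_{v_\xi}\equiv\langle c-g,\xi\rangle$ modulo $\frac1r\Z$. By (D2), $c-g$ is $(r,R)$-rational. Each $c_i$ is also $(r,R)$-rational. If $C$ is large, (D1) forces $g=0$, as required.

At most one $S_i$ is left over. So $\deg M_F$ is a difference of two $(r,R)$-rational numbers, and $\deg M_F\ge r/R^2$ by (D1). For large $C$ this is a contradiction, and the claim follows.

{\bf Step III - Conclusion.} Average the divisor of Step II with the big divisor $K_Z+B_1+M$. We find a multiple $N$ of $r$, with $R\le N\lesssim R^2/r$, such that $K_Z+(1-\lambda/2)B_1+NM$ is big. The divisor $NM$ is integral outside the support of $B_1$, and the non-zero coefficients of $B_1$ are at least $1/2$. So there is $B_3$ with
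$$(1-\lambda/2)B_1\le B_3\le(1-\lambda/4)B_1$$
such that $\roundup{8/\lambda}(B_3+NM)$ is integral. By (B2), a bounded multiple $H$ of $K_Z+B_3+NM$ is integral and defines a birational map.

By \eqref{B1}, $K_Z+B_3+NM\le K_Z+B_0+NL$. For $\gamma=\delta/(N-1+\delta)\ge\delta/N$ we have
$$D=(1-\gamma)\big(K_Z+B_0+(1-\delta)L\big)+\gamma\big(K_Z+B_0+NL\big).$$
Therefore $(m-1)D+M-(2n+1)H$ is big for $m\ge CN/\delta$. By \cite[Lemma 2.3.4]{HMX1}, the divisor $(m-1)D+M$ is then potentially birational, and
$$K_Z+\roundup{(m-1)D+M}=\roundup{mD-B}$$
defines a birational map. If $r\mid m$, the fractional part of $mD$ is at most $B_0\le B$, so $\roundup{mD-B}\le\round{mD}$. Finally, $N/\delta\lesssim R^{2^{n+1}+1}/r$.
\end{proof}

\section{Optimality of the exponents.}

In this section we prove Theorem \ref{sharp}. On $\Z^{d+1}$, with basis $e_0,\dots,e_d$ and coordinates $y_0,\dots,y_d$, put $|y|=\sum y_i$ and $\deg y=|y|+y_d$. Let $\Sigma$ be the simplex with vertices $e_0,\dots,e_{d-1},e_d-e_0$. It is a unimodular simplex of the hyperplane $\deg y=1$. Every point of this hyperplane with positive coordinates lies in its interior.

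\begin{lem}\label{toric}
Let $r\ge2$, and let $\ell_i$ be finitely many integral linear forms, primitive on $\ker(\deg)$, with $k_i=-\min_\Sigma\ell_i\in[1,r]$. Assume that $\Pi=\{\deg y=1,\ \text{all }\ell_i\ge0\}$ is non-empty and lies in the interior of $\Sigma$. Assume also that some integral linear form maps $\Pi$ onto an interval of length $\omega>0$. Then there is a projective klt pair $(X,\Delta)$ of dimension $d$ and Kodaira dimension $\dim\Pi$, with $r\Delta$ integral, such that $|\round{m(K_X+\Delta)}|$ does not induce the Iitaka fibration for any $m<r/\omega$.
\end{lem}
\begin{proof}
Discarding redundant forms, we may assume that the $\ell_i$ define distinct rays. Take a smooth projective toric variety $X$ whose fan refines the normal fan of $\Sigma$ and contains these rays. Let $D_i$ be the corresponding divisors and $\partial X$ the toric boundary. Let $\Gamma$ be a general member of the free linear system with polytope $\Sigma$, and put
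$$\Delta=\partial X-\sum\frac{k_i}rD_i+\frac1r\Gamma.$$
Take $K_X=-\partial X$ and $j=\round{m/r}$. Then $\round{m(K_X+\Delta)}\le j(\Gamma-\sum k_iD_i)$, with equality if $r\mid m$. The sections of the right side are spanned by the lattice points of $j\Pi$. So the Kodaira dimension is $\dim\Pi$. If $j\omega<1$, these lattice points lie in a proper affine subspace of the span of $j\Pi$, and the image of the system has smaller dimension.

Since $\Pi$ lies in the interior of $\Sigma$, every component of $\round\Delta$ lies in the stable base locus of $K_X+\Delta$. An MMP, which is toric, contracts all of them. The resulting pair is klt and has the same sections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $q$ be the largest odd integer with $2q+1\le r$, so that $q\ge\max(3,r/4)$.

\emph{Case 1 $(\kappa<d)$.} Put $f=d-\kappa$. Define $n_i=qn_0\cdots n_{i-1}+1$ for $0\le i<f$, and $D=n_0\cdots n_{f-1}$. Put $D_j=D$ for $f\le j<d$, and $D_d=D+1$. Starting from $Q_f=q$, define
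$$N_j=Q_jD_j+1,\qquad Q_{j+1}=Q_jN_j\qquad(f\le j\le d).$$
Put $\rho=q/Q_{d+1}$. By induction,
$$\sum_{i<f}\frac q{n_i}=1-\frac1D,\qquad\sum_{j\ge f}\frac{qD_j}{N_j}=1-\rho,\qquad qD\ge q^{2^f},\qquad DQ_{d+1}\ge q^{2^{d+1}}.$$
Consider the forms
\begin{gather*}
\ell_i=n_iy_i-q|y|\quad(0\le i<f),\qquad\ell_*=D(y_f+\dots+y_d)-|y|,\\
\ell_j=N_jy_j-q\deg y+\ell_0\quad(f\le j\le d).
\end{gather*}
Their minima on $\Sigma$ lie between $-2q-1$ and $-1$. A form is primitive on $\ker(\deg)$ if the differences of its values at the vertices of $\Sigma$ are coprime. We check this in turn.
\begin{itemize}
\item For $\ell_0$ and $\ell_*$ one of the differences is $1$. The same holds for $\ell_j$ with $f\le j<d$ when $d\ge3$.
\item For $\ell_i$ with $0<i<f$, two of the differences are $q$ and $n_i$.
\item For $\ell_d$, two of them are $q+1$ and $Q_d(D+1)$, and the latter is $-1$ modulo $q+1$.
\item For $\ell_1$ when $d=2$, two of them are the odd number $q+2$ and $q^2+q+2$, and the latter is $4$ modulo $q+2$.
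\end{itemize}

We have $\sum_{i<f}\ell_i/n_i+\ell_*/D=0$. So $\ell_0,\dots,\ell_{f-1}$ and $\ell_*$ vanish on $\Pi$. Thus $\Pi$ is the $\kappa$-dimensional simplex
$$\sum_{j\ge f}D_jy_j=1,\qquad y_j\ge\frac q{N_j}\quad(j\ge f),\qquad y_i=\frac{qD}{n_i}\sum_{j\ge f}y_j\quad(i<f),$$
and all coordinates are positive on it. Its vertices are obtained from $(q/N_j)_{j\ge f}$ by adding $\rho/D_j$ to the $j$-th coordinate. So $y_f+\dots+y_d$ maps $\Pi$ onto an interval of length $\omega=\rho/(D(D+1))$. Lemma \ref{toric} applies, and
$$\frac r\omega\ge D^2Q_{d+1}\ge q^{2^{d+1}+2^f-1}=q^{e(d,\kappa)}.$$

\emph{Case 2 $(\kappa=d)$.} Use the forms of Case 1 with $f=1$, but omit $\ell_*$. Now $D=q+1$ and $\deg y=\ell_0+\sum_{j\ge1}D_jy_j$. On the hyperplane $\deg y=1$ we have $y_j=(q-\ell_0+\ell_j)/N_j$ for $j\ge1$, and therefore
$$\Big(1-\frac{1-\rho}q\Big)\ell_0+\sum_{j\ge1}\frac{D_j}{N_j}\ell_j=\rho.$$
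So $\Pi$ is a $d$-dimensional simplex, on which $\ell_0\le2\rho$ and all coordinates are positive. The form $y_1$ maps it onto an interval of length $\omega\le3\rho/D$. Lemma \ref{toric} applies, and $r/\omega\ge DQ_{d+1}/3\ge q^{e(d,d)}/3$.
\end{proof}

\end{document}
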